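# On the Gromov width of polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the largest symplectic ball inside a convex body with the thinnest symplectic cylinder around it, without assuming any symmetry. We prove that for a polytope in $\mathbb R^{2n}$ with $N$ vertices the two capacities differ by a factor of at most $C\log^{13/2}N$, and we obtain the analogous bound for convex hulls of $N$ ellipsoids. Up to this factor, all normalized capacities of such a body are given by one semidefinite program.

**Contents.** 1 Introduction · 2 Rigidity · 3 Flexibility · Appendix

## 1 Introduction

By John's theorem, a convex body $K\subset\mathbb R^{2n}$ lies between two homothetic ellipsoids of ratio $2n$. Endow $\mathbb R^{2n}$ with $\omega_0=\sum dx_i\wedge dy_i$. Let $c_G(K)$ be the supremum of $\pi r^2$ over the balls $B^{2n}(r)$ which symplectically embed into $\operatorname{int}K$, and let $c_Z(K)$ be the infimum of $\pi r^2$ over the cylinders $B^2(r)\times\mathbb R^{2n-2}$ into which $\operatorname{int}K$ embeds. Gromov's Nonsqueezing Theorem [G] says that $c_G\le c_Z$, and every normalized symplectic capacity lies between the two. They agree on ellipsoids, so $c_Z(K)\le 4n^2c_G(K)$.

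It was long conjectured that $c_G=c_Z$ on convex bodies. Haim-Kislev and Ostrover [HO] showed that this is false. What survives is the conjecture that $c_Z/c_G$ is bounded independently of the dimension, see [Os, GO]. Gluskin and Ostrover [GO] proved such a bound for the ratio of $c_Z$ and the Ekeland–Hofer–Zehnder capacity of centrally symmetric bodies, and their constant was improved in [AK]. These results produce no balls. Large balls were recently constructed in products of a symmetric body with its polar [OA], and it follows that $c_G=c_Z$ on symmetric Lagrangian products [TZ]. Without symmetry, the published bounds known to us are powers of $n$, even for simplices.

The difficulty is already visible for the simplex spanned by $0$ and the unit vectors. The volume of its John ellipsoid shows that linearly embedded balls have capacity at most $\pi/4n^2$. Applying $re^{i\phi}\mapsto 2re^{i\phi/4}$ in each coordinate plane, however, maps a slit ball of capacity $\pi/8n$ into it. This map relies on the facets being adapted to the symplectic form. We ask:

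*"How large a ball fits into a polytope whose facets are in arbitrary position?"*

Throughout, $C$ denotes absolute constants which may change from line to line. Ellipsoids may be degenerate, so that points are ellipsoids.

**Theorem 1.** *Let the convex body $K\subset\mathbb R^{2n}$ be the convex hull of $N$ ellipsoids, and set $\Lambda=1+\log(nN)$. Then*
$$c_Z(K)\le C\Lambda^{13/2}\,c_G(K).$$
*In particular, on polytopes with $N$ vertices all normalized capacities agree up to a factor $C\log^{13/2}N$.*

For simplices, for polytopes with polynomially many vertices, and for Lagrangian products of two such polytopes, a power of $n$ is thus replaced by a power of $\log n$.

Computing the Ekeland–Hofer–Zehnder capacity of a simplex is NP-hard [LV]. Our second result states that all capacities can nevertheless be estimated by convex optimization. Let $J$ be the matrix of $\omega_0$.

**Theorem 2.** *Let $K\ni0$ be a full-dimensional polytope with vertices $u_1,\dots,u_N$, and let*
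$$M=\min\Big\{\sum m_j\ \Big|\ m_j\ge0,\ \ \sum m_j\,u_ju_j^T+iJ\ \text{ is positive semidefinite}\Big\}.$$
*Then*
$$\frac{1}{C\,M\log^{11/2}N}\le c_G(K)\le c_Z(K)\le\frac{C\log N}{M}.$$

These theorems do not settle the conjecture itself: a logarithmic factor remains, and the estimate deteriorates when $N$ is exponential in $n$.

**Question 1.** *Is $c_Z/c_G$ bounded on simplices?*

**Question 2.** *Does Theorem 1 hold with $N$ the number of facets?*

Section 2 finds a thin cylinder and, dually, a Euclidean structure adapted to $K$. Section 3 builds the ball. We view a part of $K$ as fibred over a round base, with Lagrangian fibres which are wide but lopsided, and we arrange that the ball uses only one side of each fibre.

## 2 Rigidity

Let $(V,\omega)$ be a symplectic vector space of dimension $2n$. For $\xi\in V^*$ define $X_\xi\in V$ by $\omega(X_\xi,\cdot)=\xi$, and write $\{\xi,\eta\}=\omega(X_\xi,X_\eta)$. Given a convex body $K$ with support function $h_K$, let $w(\xi)=h_K(\xi)+h_K(-\xi)$ be its width, and set
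$$b(K)=\inf\{w(\xi)\,w(\eta)\mid\{\xi,\eta\}=1\}.$$

**Proposition 2.1.** $c_Z(K)\le b(K)$.

*Proof.* Two linear functions with bracket $1$ belong to a system of linear symplectic coordinates. In these coordinates $\operatorname{int}K$ lies in the product of $\mathbb R^{2n-2}$ with an open rectangle of area $w(\xi)w(\eta)$. This rectangle is symplectomorphic to a disc. ∎

From now on $K$ is the convex hull of the sets $u_j+E_j$, $1\le j\le N$, where the $E_j$ are centred ellipsoids. We may assume $0\in K$. Define Hilbertian seminorms on $V^*$ by
$$q_j(\xi)^2=\xi(u_j)^2+h_{E_j}(\xi)^2 .$$
Then $w\le2\sqrt2\,\max_jq_j$. For a probability vector $\mu$ put $|\xi|_\mu^2=\sum\mu_jq_j(\xi)^2$. Let $M(K)$ be the smallest number $M$ for which some $\mu$ satisfies
$$|\{\xi,\eta\}|\le M\,|\xi|_\mu|\eta|_\mu\qquad\text{for all }\xi,\eta\in V^*. \tag{1}$$
Since the bracket is nondegenerate, (1) forces $|\cdot|_\mu$ to be a norm.

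We will twice use a standard consequence of Gaussian concentration. If $g$ is a centred Gaussian vector and $p_1,\dots,p_N$ are seminorms, then
$$\mathbb E\max_jp_j(g)^2\le C\Lambda\,\max_j\mathbb E\,p_j(g)^2. \tag{2}$$

**Proposition 2.2.** $c_Z(K)\le C\Lambda/M(K)$.

*Proof.* This is a factorization argument of Pietsch type, cf. [P]. By the definition of $b=b(K)$,
$$\{\xi,\eta\}\le 4b^{-1}\big(\max_jq_j(\xi)^2+\max_jq_j(\eta)^2\big).$$
Given finitely many pairs $(\xi_i,\eta_i)$, apply this to $\xi=\sum g_i\xi_i$ and $\eta=\sum g_i\eta_i$, where the $g_i$ are independent standard Gaussians. Taking expectations and using (2), we obtain
$$\sum_i\{\xi_i,\eta_i\}\le\frac M2\max_j\sum_i\big(q_j(\xi_i)^2+q_j(\eta_i)^2\big)\qquad\text{with } M=C\Lambda/b .$$
The vectors in $\mathbb R^N$ with $j$-th entry
$$\frac M2\sum_i\big(q_j(\xi_i)^2+q_j(\eta_i)^2\big)-\sum_i\{\xi_i,\eta_i\}$$
therefore form a convex cone which misses the open negative orthant. A separating hyperplane yields a probability vector $\mu$ with $\{\xi,\eta\}\le\frac M2(|\xi|_\mu^2+|\eta|_\mu^2)$. Replacing $(\xi,\eta)$ by $(\pm t\xi,\eta/t)$ gives (1). Hence $M(K)\le C\Lambda/b$, and Proposition 2.1 applies. ∎

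## 3 Flexibility

The goal of this section is the matching lower bound.

**Theorem 3.1.** $c_G(K)\ge 1/\big(C\Lambda^{11/2}M(K)\big)$.

### 3.1 Products with a lopsided fibre

For a convex body $A\subset\mathbb R^n$ set $A^\#=\{x\mid |x\cdot a|\le1\text{ for all }a\in A\}$.

**Proposition 3.2.** *If $0\in\operatorname{int}A$, then $c_G(A^\#\times A)\ge1/7\pi$ for the form $\sum dx_j\wedge dp_j$.*

The origin may be arbitrarily close to $\partial A$. The scheme of the proof is borrowed from the symmetric case [OA]: one integrates the Laplacian of a high power of a holomorphic function along vertical lines. Here the function is chosen so that the integral is almost nonnegative. Step 4 is the familiar passage from logarithmic poles to balls, cf. [MP].

*Proof.* Choose finitely many $a_i\in A$ whose convex hull contains $\frac12A$. Choose $\delta>0$ with $-2\delta A\subset A$, and $T$ with $2e^{-T}\le\min(1,\delta/2)$. We will take a large integer $k$, and $O(1)$ denotes bounds independent of $k$.

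**Step 1.** For $\zeta=s+it$ set
$$g_1(\zeta)=e^{-i\zeta}-1,\qquad g_2(\zeta)=e^{i\delta\zeta-\delta(T+1)}g_1(\zeta).$$
Thus $|g_1|^2=1-2e^t\cos s+e^{2t}$ and $|g_2|=e^{-\delta(t+T+1)}|g_1|$. Let
$$D=\{|s|<\pi/2,\ |g_1|<1,\ |g_2|<1\}.$$
Since $|g_2|\to\infty$ as $t\to-\infty$, the coordinate $t$ is bounded below on $D$. The condition $|g_1|<1$ reads $e^t<2\cos s$. So $D$ is bounded, $\cos s\ge c_0>0$ on $D$, and $\max(|g_1|,|g_2|)=1$ on $\partial D$. In $D$, both functions vanish only at $0$.

**Step 2.** Put $\psi_\nu=|g_\nu|^{2k}$ and
$$\rho_1(\zeta)=\int_{-\infty}^t\Delta\psi_1(s+it')\,dt',\qquad \rho_2(\zeta)=\int_{-T}^t\Delta\psi_2(s+it')\,dt'.$$
We claim that on $D$
$$0\le\rho_1\le6k\psi_1+O(1),\qquad -9k\delta\,\psi_2\le\rho_2\le O(1). \tag{3}$$

With $Q(r)=1-2r\cos s+r^2$ we have $\rho_1=4k^2\int_0^{e^t}Q^{k-1}r\,dr$. For $r\le\frac32\cos s$ we have $Q\le e^{-c_0r/2}$, so this range contributes at most $64/c_0^2$. For $r\ge\frac32\cos s$ we have $r\le\frac32Q'$, so that range contributes at most $6k\psi_1$.

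For $t\le-T$ we have $|\nabla\log|g_1||=e^t/|g_1|\le\delta/2$. Hence $\partial_t\log|g_2|\le-\delta/2$ and $|\nabla\log|g_2||\le3\delta/2$. It follows that
$$\Delta\psi_2\le9k^2\delta^2\psi_2\le-9k\delta\,\partial_t\psi_2 ,$$
and so $-9k\delta\psi_2\le\rho_2\le0$ for these $t$. If $\zeta\in D$ and $t>-T$, then $|g_2|\le e^{-\delta}$ on the segment of integration, and $0\le\rho_2\le O(1)\,k^2e^{-2\delta(k-1)}$. This proves (3).

**Step 3.** Let $\psi=\psi_1+\psi_2$ and $\rho=\rho_1+\rho_2$. For $z=x+iy\in\mathbb C^n$ put $\tau(z)=\sum_i\psi(a_i\cdot z)$, and let
$$\Omega=\{z\mid a_i\cdot z\in D\text{ for all }i,\ \ \tau(z)<1\}.$$
This set is bounded independently of $k$, and $\{\tau\le1/e\}\cap\Omega$ is compact. Define
$$\Phi(z)=(x,p),\qquad p=4y+\sum_i\rho(a_i\cdot z)\,a_i .$$
Write $d^cf=\sum(f_{x_j}dy_j-f_{y_j}dx_j)$. Since $\partial_t\rho=\Delta\psi$, the map $\Phi$ pulls $\sum dx_j\wedge dp_j$ back to the Kähler form $\omega'=dd^c(\tau+|z|^2)$. Since $\rho$ is nondecreasing in $t$, the map $y\mapsto p$ is strictly monotone for fixed $x$. So $\Phi$ is an embedding.

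On $\Omega$ we have $|a_i\cdot x|<\pi/2$, whence $x\in\pi A^\#$. By (3) and the choice of $\delta$, we have $p\in(6k\tau+O(1))A$. For large $k$, therefore,
$$\Phi(\Omega)\subset\pi A^\#\times7kA. \tag{4}$$

**Step 4.** Choose a smooth convex increasing function $\chi$ with $\chi(u)=e^u$ for $u\ge-1$ and $\chi'=\frac14$ near $-\infty$. The function $\chi(\log\tau)$ is plurisubharmonic. Near $0$ it is at most $\frac k2\log|z|$ plus a constant.

Pick $C'$ with $\frac k5\log(|z|^2+1)-C'\le-1$ on $\Omega$. Then pick $r_0\le1$ so small that $\{|z|\le r_0\}\subset\Omega$ and
$$\chi(\log\tau)+1<\tfrac{2k}5\log|z|-C'\qquad\text{for }0<|z|\le r_0 .$$
Let $\tilde\tau$ be the regularized maximum [D, Lemma I.5.18] of $\chi(\log\tau)$ and $\theta=\frac k5\log(|z|^2+r_0^2)-C'$, chosen to equal the maximum wherever these differ by at least $1$. It is smooth and plurisubharmonic. It equals $\theta$ for $|z|\le r_0$ and equals $\tau$ outside a compact set.

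The segment from $\omega'$ to $\omega''=dd^c(\tilde\tau+|z|^2)$ consists of Kähler forms, and $\omega''-\omega'$ has a compactly supported primitive. By Moser's argument, $(\Omega,\omega')$ is symplectomorphic to $(\Omega,\omega'')$.

On $\{|z|<r_0\}$ we have $\omega''=dd^cf(|z|^2)$ with $f(v)=\frac k5\log(v+r_0^2)+v$. The map $z\mapsto2\sqrt{f'(|z|^2)}\,z$ identifies this set with the standard ball of capacity $4\pi r_0^2f'(r_0^2)\ge2\pi k/5>k$. Together with (4), this gives $7\pi k\,c_G(A^\#\times A)\ge k$. ∎

### 3.2 Lifting the base

We next find a product as above inside a convex body. Suppose that $V$ carries a Euclidean structure. Given a Lagrangian subspace $L\subset V$, let $F\subset V^*$ be its annihilator.

**Proposition 3.3.** *Assume that $|\{\xi,\eta\}|\le|\xi||\eta|$. Let $K'$ be a convex body whose support function $h$ satisfies, for some $R\ge2$ and $\kappa\ge1$,*

1. *$|\xi|/R\le h(\xi)\le3|\xi|$ for all $\xi$,*
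2. *$h(\xi)+h(-\xi)\ge|\xi|$ for all $\xi$,*
3. *$h(\xi)\ge|\xi|/\kappa$ for all $\xi\in F$.*

*Then $c_G(K')\ge1/(C\kappa^3\log R)$.*

We will lift a ball in $L^*$ to a Lagrangian graph inside $K'$. As in weak KAM theory [CIPP], this is possible once all loops have nonnegative action. The loops are estimated by Young's dyadic refinement [Y].

*Proof.* **Step 1.** For $x\in L^*$ let $\hat x\in V^*$ be its extension by zero on the orthogonal complement of $L$. Set
$$\sigma x=X_{\hat x}-\tfrac12\operatorname{pr}_LX_{\hat x},$$
where $\operatorname{pr}_L$ is the orthogonal projection. Then $|\sigma x|\le|x|$, and $\omega(\sigma x,p)=x(p)$ for $p\in L$. Moreover $\omega(\sigma x,\sigma x')=0$, because $\hat x(\operatorname{pr}_LX_{\hat x'})=\omega(X_{\hat x},X_{\hat x'})$. So $(x,p)\mapsto\sigma x+p$ is a linear symplectomorphism $L^*\times L\to V$.

**Step 2.** Consider a piecewise linear arc $\Xi$ in $V^*$, and put $x=\Xi|_L$. Let $l=\int h(\dot\Xi)\,dt$. Let $\Delta\Xi$ and $\Delta x$ be the total increments, and let $x_0$ be the initial value of $x$. We claim that, with $\varrho=13\kappa(l+|\Delta x|)$,
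$$\Big|\int\dot\Xi(\sigma x)\,dt\Big|\le\varrho|x_0|+C\varrho^2\log R. \tag{5}$$

The covector $\Delta\Xi-\widehat{\Delta x}$ lies in $F$, and its $h$-value is at most $l+3|\Delta x|$. By (iii) we get $|\Delta\Xi|\le4\kappa(l+|\Delta x|)$.

Now partition the arc, with increments $\Delta_i$, and let $\eta$ be the sum of any subset of the $\Delta_i$. Then $h(\eta)+h(\Delta\Xi-\eta)\le l$. By (i) and (ii),
$$|\eta|\le h(\eta)+h(\Delta\Xi-\eta)+h(-\Delta\Xi)\le l+3|\Delta\Xi|\le\varrho .$$
Averaging $|\sum\pm\Delta_i|^2$ over all signs gives
$$\sum|\Delta_i|^2\le4\varrho^2\qquad\text{for every partition.} \tag{6}$$

The Euclidean length of the arc is at most $Rl\le R\varrho$. Divide it into $2^j$ pieces of equal length, and let $S_j$ be the corresponding Riemann sum for the integral in (5), with $x$ evaluated at the left endpoints. Then $|S_0|\le\varrho|x_0|$. The difference $|S_{j+1}-S_j|$ is at most half the sum of the squared increments of the finer partition. By (6),
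$$|S_{j+1}-S_j|\le\varrho^2\min(2,\,2^{-j}R^2).$$
Summing over $j$ proves (5).

**Step 3.** Call a piecewise linear path $\Xi$ *admissible* if it starts at $0$ and $|x|<r$ along it. Its *action* is
$$\int\big(h(\dot\Xi)-\dot\Xi(\sigma x)\big)\,dt .$$
Suppose that $x$ returns to $0$, and let $l$ be the total $h$-length. If $l\le r$, apply (5) with $x_0=\Delta x=0$. If $l>r$, cut the path into at most $2l/r$ arcs of $h$-length at most $r$, and apply (5) to each. In both cases
$$\int\dot\Xi(\sigma x)\,dt\le C_1\kappa^2\,r\,l\log R$$
with an absolute constant $C_1$. Fix $r=1/(C_1\kappa^2\log R)$. Then all such paths have nonnegative action.

For $|x|<r$, let $H(x)$ be the infimum of the actions of the admissible paths ending over $x$. Then $H(0)\ge0$. Appending a segment gives
$$H(x+\xi|_L)\le H(x)+h(\xi)-\xi\big(\sigma(x+\tfrac12\xi|_L)\big)$$
whenever $x$ and $x+\xi|_L$ lie in the ball of radius $r$. Thus $H$ is finite and Lipschitz. Where $H$ is differentiable, $\xi(\sigma x+dH(x))\le h(\xi)$ for all $\xi$, that is,
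$$\sigma x+dH(x)\in K'. \tag{7}$$
Since $K'$ is convex and $\sigma$ is linear, (7) survives convolution with an even mollifier. We may thus assume that $H$ is smooth and that (7) holds for all $|x|<r/2$.

**Step 4.** Let $A=K'\cap L$. By (i), it contains $0$ in its relative interior. The map
$$(x,p)\mapsto\sigma x+dH(x)+p$$
symplectically embeds $\{|x|<r/2\}\times A$ into $2K'$.

It remains to see that $A$ is wide. Let $e\in L$ be a unit vector. By (ii), $e=v-v'$ with $v,v'\in K'$, and $|v|\le3$ by (i). By (iii), the image of $K'$ in $V/L$ contains the ball of radius $1/\kappa$. So there is $a\in K'$ with $a+v/3\kappa\in L$. Both $a+v/3\kappa$ and $a+v'/3\kappa$ then lie in $2A$, whence $e/6\kappa\in A-A$.

It follows that $|x|\le12\kappa$ on $A^\#$. Our product therefore contains the interior of $\frac r{24\kappa}A^\#\times A$, and Proposition 3.2 gives $c_G(K')\ge r/C\kappa$. ∎

### 3.3 The choice of the Lagrangian subspace

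We return to the body $K$ of Section 2. Fix $\mu$ satisfying (1) with $M=M(K)$, and write $|\cdot|=|\cdot|_\mu$.

Condition (iii) asks for a Lagrangian version of Kashin's theorem on Euclidean sections of $\ell_1$ [K]. A Haar-random subspace will not do, since the eigenvalues of the bracket may have wildly different sizes. We instead use a random matrix which couples each block of eigenvalues only with its neighbours.

**Proposition 3.4.** *There are numbers $\nu_j\ge0$ with $\sum\nu_j\le1$ and a Lagrangian subspace $L$, with annihilator $F$, such that $\|\xi\|=\sum\nu_jq_j(\xi)$ satisfies*
$$\|\xi\|\le|\xi|\le C\Lambda\sqrt n\,\|\xi\|\ \text{ on }V^*,\qquad|\xi|\le C\Lambda^{3/2}\|\xi\|\ \text{ on }F.$$

For a bounded subset $\mathcal A$ of a Euclidean space, write $\gamma(\mathcal A)=\mathbb E\sup_{\alpha\in\mathcal A}|\langle g,\alpha\rangle|$, with $g$ a standard Gaussian vector. A linear map of norm $t$ multiplies $\gamma$ by at most $t$, and all points of $\mathcal A$ have norm at most $C\gamma(\mathcal A)$. We use the following form of the matrix deviation inequality [V, Theorem 11.1.5].

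*If $G$ is a matrix with independent standard Gaussian entries and $f$ is a seminorm with $f\le|\cdot|$, then*
$$\mathbb E\sup_{\alpha\in\mathcal A}|f(G\alpha)-\mathbb Ef(G\alpha)|\le C\gamma(\mathcal A). \tag{8}$$

*Proof of Proposition 3.4.* **Step 1.** Choose orthonormal coordinates $\xi=(\alpha,\beta)\in\mathbb R^n\times\mathbb R^n$ on $V^*$ in which the bracket is $\sum\lambda_i\,d\alpha_i\wedge d\beta_i$, with $\lambda_1\ge\dots\ge\lambda_n>0$.

Split $\{1,\dots,n\}$ into $m\le C\Lambda$ consecutive blocks of sizes $d_1,\dots,d_m$ with $d_{k+1}\le d_k\le6d_{k+1}$ and $d_m\le2$. For instance, take $2^m-1\le n<2^{m+1}-1$ and $d_k=2^{m-k}$ for $k\ge2$. From now on $\alpha_k,\beta_k\in\mathbb R^{d_k}$ denote the blocks of $\alpha$ and $\beta$.

Let $g_k$ be a standard Gaussian vector in the $2d_k$-dimensional subspace of $V^*$ with coordinates $(\alpha_k,\beta_k)$. Set
$$s_j^2=\frac1m\sum_k\frac{\mu_j\,\mathbb E\,q_j(g_k)^2}{2d_k},\qquad\nu_j=\sqrt{\mu_j}\,s_j .$$
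Then $\sum s_j^2=1$. By the Cauchy–Schwarz inequality, $\sum\nu_j\le1$ and $\|\xi\|\le|\xi|$. Indices with $s_j=0$ contribute nothing to $|\cdot|$ and are omitted below. We have
$$|\langle\xi,g_k\rangle|\le\sum_j\mu_jq_j(\xi)q_j(g_k)\le\|\xi\|\max_j\frac{\sqrt{\mu_j}\,q_j(g_k)}{s_j}.$$
Each term in the maximum has second moment at most $2md_k$. Let $\mathcal B=\{\|\xi\|\le1\}$. By (2),
$$\gamma\big(\{(\alpha_k,\beta_k)\mid\xi\in\mathcal B\}\big)\le C\Lambda\sqrt{d_k}. \tag{9}$$
In particular $|(\alpha_k,\beta_k)|\le C\Lambda\sqrt{d_k}$ on $\mathcal B$, and so $|\xi|\le C\Lambda\sqrt n\,\|\xi\|$.

**Step 2.** Let $D_k$ be the diagonal matrix of the $\lambda_i$ in the $k$-th block. Given linear maps $G_k\colon\mathbb R^{d_k}\to\mathbb R^{d_{k+1}}$ for $1\le k<m$, put $G_k'=D_k^{-1}G_k^TD_{k+1}$. Because the $\lambda_i$ decrease, $G_k'$ has operator norm at most that of $G_k$. Define $F$ by the equations
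$$\beta_k=G_{k-1}\alpha_{k-1}+G_k'\alpha_{k+1},\qquad1\le k\le m,$$
where undefined terms are zero. These say that $\beta=S\alpha$ for a matrix $S$ such that $\operatorname{diag}(\lambda_i)\,S$ is symmetric. So $F$ has dimension $n$ and the bracket vanishes on it. It is therefore the annihilator of a Lagrangian subspace $L$.

**Step 3.** We choose $G_{m-1},\dots,G_1$ in this order, each of norm at most $12$. Suppose that the maps with index larger than $k$ have been chosen. Put $d=d_{k+1}$ and
$$\mathcal A=\{\alpha_k\mid\xi\in\mathcal B\},\qquad\mathcal Y=\{\beta_{k+1}-G'_{k+1}\alpha_{k+2}\mid\xi\in\mathcal B\}.$$
By (9), both $\gamma(\mathcal A)$ and $\gamma(\mathcal Y)$ are at most $C\Lambda\sqrt d$, with a constant independent of $k$. Define a seminorm on $\mathbb R^d$ by
$$f(y)=\sup\big\{\langle y,u\rangle\ \big|\ |u|\le1,\ \ h_{\mathcal Y}(u)\le4\gamma(\mathcal Y)/\sqrt d\,\big\}.$$
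Then $f\le|\cdot|$, and $f\le C\Lambda$ on $\mathcal Y$.

A standard Gaussian vector $g\in\mathbb R^d$ satisfies $|g|\ge\sqrt d/2$ and $h_{\mathcal Y}(g)\le4\gamma(\mathcal Y)$ with probability at least $\frac14$. In this event the choice $u=g/\max(|g|,\sqrt d)$ shows that $f(g)\ge\sqrt d/4$. Hence $\mathbb Ef(g)\ge\sqrt d/16$.

Let $G_k$ be $d^{-1/2}$ times a standard Gaussian matrix. Its expected norm is at most $1+\sqrt6<4$, and $\mathbb Ef(G_k\alpha)\ge|\alpha|/16$. By (8) and Markov's inequality, some realization has norm at most $12$ and satisfies
$$|\alpha|/16\le f(G_k\alpha)+C\Lambda\qquad\text{for all }\alpha\in\mathcal A .$$
We fix such a realization.

**Step 4.** Let $\xi\in F\cap\mathcal B$. For $k<m$, the equation for $\beta_{k+1}$ shows that $G_k\alpha_k\in\mathcal Y$. By Step 3, $|\alpha_k|\le C\Lambda$. The same bound holds for $k=m$, by (9) and $d_m\le2$. Finally $|\beta|\le24|\alpha|$, and so $|\xi|\le C\Lambda\sqrt m\le C\Lambda^{3/2}$. ∎

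### 3.4 Summary

*Proof of Theorem 3.1.* Let $K_j\subset K$ be the convex hull of $0$ and $u_j+E_j$. Its support function is $h_j(\xi)=\max\big(0,\xi(u_j)+h_{E_j}(\xi)\big)$, so
$$h_j\le\sqrt2\,q_j,\qquad\max\big(h_j(\xi),h_j(-\xi)\big)\ge q_j(\xi).$$
Let $K_0$ be the convex set with support function $h_0=(\sum\mu_jh_j^2)^{1/2}$. Then $0\in K_0\subset K$, and
$$h_0(\xi)\le\sqrt2\,|\xi|,\qquad h_0(\xi)+h_0(-\xi)\ge|\xi| .$$

Let $Z$ be the symmetric body whose support function is the norm $\|\cdot\|$ of Proposition 3.4. Since
$$K_j\supset\tfrac12[0,u_j]+\tfrac12(u_j+E_j)\supset\tfrac34u_j+\tfrac14\big([-u_j,u_j]+E_j\big),$$
the set $K_j$ contains a translate of the ellipsoid with support function $q_j/4$. Hence $K\supset\sum\nu_jK_j$ contains a translate of $\frac14Z$. By convexity, $K$ contains a translate of $\frac18K'$, where $K'=K_0+Z$.

The support function of $K'$ is $h_0+\|\cdot\|$. By Proposition 3.4, it satisfies conditions (i)–(iii) of Proposition 3.3 with $R=C\Lambda\sqrt n$ and $\kappa=C\Lambda^{3/2}$. By (1), the bracket of the form $M(K)\,\omega$ has norm at most $1$. Applying Proposition 3.3 to this form, we conclude that
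$$M(K)\,c_G(K)\ge\frac1{C\kappa^3\log R}\ge\frac1{C\Lambda^{11/2}}. \qquad ∎$$

Together with Proposition 2.2, this gives
$$\frac1{C\Lambda^{11/2}M(K)}\le c_G(K)\le c_Z(K)\le\frac{C\Lambda}{M(K)}. \tag{10}$$
A full-dimensional polytope has $N>2n$ vertices, so in that case $\Lambda\le3\log N$. Theorem 1 follows.

## Appendix. The semidefinite program

Let $K$ be as in Theorem 2, so that $q_j(\xi)=|\xi(u_j)|$. Given $m_j\ge0$, set $Q=\sum m_ju_ju_j^T$. Evaluating the Hermitian form $Q+iJ$ on vectors $\xi+i\eta$, we see that it is positive semidefinite if and only if
$$2|\{\xi,\eta\}|\le Q(\xi,\xi)+Q(\eta,\eta)\qquad\text{for all }\xi,\eta .$$
After rescaling $\xi$ against $\eta$, this is condition (1) with $M=\sum m_j$ and $\mu_j=m_j/M$. The value of the program in Theorem 2 is therefore $M(K)$, and Theorem 2 follows from (10). ∎
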